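\documentclass[reqno]{amsart}
\usepackage{amssymb,mathrsfs,esint}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\R}{\mathbb R}
\newcommand{\MM}{\mathscr M^{3/2,2}}
\newcommand{\BB}{\mathfrak B}
\newcommand{\DD}{\mathcal D}

\begin{document}

\title{The $p$-Laplace equation with square integrable data in irregular domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the global $W^{1,2}$-estimate for the stress $|\nabla u|^{p-2}\nabla u$ in the $p$-Laplace equation, $1<p<\infty$, with right-hand side in $L^2$. For $p\neq2$ the known general results require convexity or two weak derivatives of the boundary. We show that $3/2$ derivatives suffice and that this is optimal. A $C^{1,\alpha}$-domain admits the estimate for the Dirichlet problem if and only if its boundary belongs to the Sobolev multiplier class $\MM$. No smallness is required, and the class does not depend on $p$. The condition is also sufficient for the Neumann problem. For Lipschitz domains we give a one-sided condition which covers convex boundaries, small multipliers and their sums.
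\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\geq2$, be a bounded Lipschitz domain with inner normal $\nu$, and let $1<p<\infty$. Given $f:\Omega\to\R$, we are interested in the equation
\begin{equation}\label{eq:main}
-\Div V=f,\qquad V:=|\nabla u|^{p-2}\nabla u,
\end{equation}
under one of the boundary conditions
\[
\mathrm{(D)}\quad u=0\ \text{ on }\partial\Omega,\qquad\qquad
\mathrm{(N)}\quad V\cdot\nu=0\ \text{ on }\partial\Omega.
\]
In the second case $f$ has mean zero. Our goal is to determine the domains in which the maximal regularity estimate
\begin{equation}\label{eq:aim}
\|V\|_{W^{1,2}(\Omega)}\lesssim\|f\|_{L^2(\Omega)}
\end{equation}
is valid.

For $p=2$ this estimate is classical in smooth and in convex domains, see \cite{Gr}. Maz'ya and Shaposhnikova \cite[Chapter 14]{MS} proved it for (D) when the boundary charts have small norm in the space $\MM$ of Sobolev multipliers, which involves only $3/2$ derivatives.

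For $p\neq2$ the estimate is due to Cianchi and Maz'ya \cite{CM}. They treat convex domains, and Lipschitz domains of class $W^{2,1}$ whose second fundamental form $\mathcal B$ satisfies
\begin{equation}\label{eq:CM}
\int_E|\mathcal B|\,d\sigma\leq c\,\operatorname{cap}(E)
\end{equation}
for a small constant $c$ and all compact $E\subset\partial\Omega$ of small diameter. Systems are considered in \cite{CM2,BCDM} and anisotropic operators in \cite{ACCFM}. We refer to \cite{APPP} for cones and a recent account of the subject. Beyond convex domains and special geometries, these results need the curvature to be a function. Half a derivative thus separates the nonlinear theory from the linear one. To our knowledge it has been open, for every $p\neq2$ and every $\alpha<1$, whether \eqref{eq:aim} holds in all $C^{1,\alpha}$-domains.

We close this gap with an idea from the work of Breit and Schwarzacher \cite{BS} on the Stokes system with Navier boundary conditions. A slip condition ties the trace of a vector field to the normal, so that the gradient of the boundary chart acts on this trace as a multiplier. This costs one derivative of the boundary, and for $W^{1,2}$-estimates it leads to the class $\MM$. Now the stress is a field of this kind: it is tangential under (N) and normal under (D). Both constraints are linear in $V$, although the equation is not.

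Theorem \ref{thm:Lip} establishes \eqref{eq:aim} in Lipschitz domains under a lower bound for the distributional Hessian of the charts, viewed as a quadratic form on $W^{1/2,2}$. It covers convex charts, condition \eqref{eq:CM}, small multipliers, and sums of these. Theorem \ref{thm:char} gives a complete answer for the Dirichlet problem in $C^{1,\alpha}$-domains, for arbitrarily small $\alpha>0$ and every $1<p<\infty$:
\[
\eqref{eq:aim}\text{ holds}\quad\Longleftrightarrow\quad\partial\Omega\in\MM .
\]
Moreover, $V\in W^{1,2}(\Omega)$ for all bounded $f$ if and only if $\partial\Omega\in W^{3/2,2}$. Both conditions are sufficient under (N) as well. We do not prove their necessity in that case.

The multiplier norm in Theorem \ref{thm:char} may be large, so the boundary term cannot be absorbed as in \cite{BS,CM,MS}. Instead we dominate $|V|$ on $\partial\Omega$ by a potential whose $W^{1,2}$-norm is at most $\varepsilon\|V\|_{W^{1,2}}+C_\varepsilon\|f\|_{L^2}$. The summation over scales behind this bound follows the nonlinear potential theory of \cite{KM,BCDKS}. The algebraic inequality for $\nabla V$ which we use goes back to \cite{CM}, see \cite{GM} for its matrix form. The link between multipliers and quadratic forms on $W^{1/2,2}$ was studied in \cite{MV}.

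\subsection{Sharpness of the boundary regularity.}
Under (D) and for $f\geq0$ we have $V=|V|\nu$ on $\partial\Omega$. Hence
\begin{equation}\label{eq:sharp}
|V(x)|\,|\nu(x)-\nu(z)|\leq2|V(x)-V(z)|,\qquad x,z\in\partial\Omega .
\end{equation}
If $|V|$ is bounded from below, $\nu$ inherits the regularity of the trace of $V$. This is the argument via Hopf's lemma used in \cite[Section 1.1]{BS}. To reach the multiplier class we need more, namely solutions for which $|V|$ lies above a prescribed function in $W^{1/2,2}(\partial\Omega)$. We construct them with a barrier. In particular, \eqref{eq:aim} holds in all $C^{1,\alpha}$-domains precisely when $\alpha>1/2$.

The characterisation does not extend to all Lipschitz domains. A square is convex, but its normal is not in $W^{1/2,2}$. In the other direction, let $\Omega\subset\R^3$ agree near the origin with the complement of a thin circular cone and be smooth elsewhere. Its normal is a multiplier by Hardy's inequality. However, for $p=2$ the positive solutions behave like $|x|^\lambda$ with $\lambda<1/2$, so that \eqref{eq:aim} fails.

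\subsection{The structure of the paper.}
Section \ref{sec:pre} collects the notation and derives the basic inequality above a graph. Lipschitz domains are treated in Section \ref{sec:Lip} and $C^{1,\alpha}$-domains in Section \ref{sec:char}. The upper and lower bounds for the stress at the boundary rest on two lemmas, which are proved in Appendices \ref{sec:A} and \ref{sec:B}.

\section{Preliminaries}\label{sec:pre}

\subsection{Conventions}
The symbol $\lesssim$ hides a constant which may depend on $n$, $p$ and $\Omega$, but not on $f$ or on approximation parameters. We write $x=(x',x_n)$, $p'=p/(p-1)$ and $(\nabla W)_{ij}=\partial_jW_i$. Balls in $\R^{n-1}$ are denoted by $B_r'$, and $\langle g\rangle_E=\fint_Eg$ is the mean of $g$ over $E$.

A \emph{solution} is a weak solution of \eqref{eq:main} with $f\in L^\infty(\Omega)$. It belongs to $W^{1,p}_0(\Omega)$ under (D) and to $W^{1,p}(\Omega)$ under (N). We say that \eqref{eq:aim} holds if it holds for all solutions. By approximation and weak lower semicontinuity it then extends to all $f\in L^2(\Omega)$. For $p>2n/(n+2)$ this concerns the weak solution, and for smaller $p$ the generalised solution of \cite{CM}, whose gradient is an a.e.\ limit of gradients of solutions.

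\subsection{Fractional spaces and Sobolev multipliers}
For a function $g$ on $\R^{n-1}$ set
\[
D_g(y)^2:=\int_{\R^{n-1}}\frac{|g(y)-g(z)|^2}{|y-z|^n}\,dz,\qquad [g]:=\|D_g\|_{L^2}.
\]
Thus $[\,\cdot\,]$ is the seminorm of $W^{1/2,2}$. The triangle inequality gives
\begin{equation}\label{eq:prod}
\big|\,[gw]-\|wD_g\|_{L^2}\big|\leq\|g\|_{L^\infty}[w].
\end{equation}
As in \cite{BS,MS}, the norm $\|\varphi\|_{\MM}$ of a Lipschitz function $\varphi$ is the norm of multiplication by $\nabla\varphi$ on $W^{1/2,2}(\R^{n-1})$.

For $w\in C_c^\infty(\R^{n-1};\R^{n-1})$ define
\[
\BB_\varphi(w):=-\sum_{i,j}\int\partial_j\varphi\,\partial_i(w_iw_j)\,dy.
\]
If $\varphi$ is smooth, this equals $\int\nabla^2\varphi(w,w)\,dy$. By Plancherel's theorem $|\int g\,\partial_ih|\lesssim[g][h]$. The product rule and \eqref{eq:prod} therefore yield, with constants depending only on $n$,
\begin{equation}\label{eq:form}
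|\BB_\varphi(w)|\lesssim[w]\,[\nabla\varphi\otimes w]\lesssim\|\nabla\varphi\|_{L^\infty}[w]^2+[w]\,\|wD_{\nabla\varphi}\|_{L^2}.
\end{equation}

\subsection{Parametrisation of domains}
A \emph{chart} at $x_0\in\partial\Omega$ consists of Cartesian coordinates centred at $x_0$, a radius $r>0$ and a Lipschitz function $\varphi:\R^{n-1}\to\R$ with $\varphi(0)=0$. We require that in $Z_r:=\{|x'|<r,\ |x_n-\varphi(x')|<r\}$ the domain is given by
\[
\Omega\cap Z_r=Q_r:=\{|x'|<r,\ 0<x_n-\varphi(x')<r\}.
\]
On the boundary we put
\[
\DD(x)^2:=\int_{\partial\Omega}\frac{|\nu(x)-\nu(z)|^2}{|x-z|^n}\,d\sigma(z).
\]

\begin{definition}\label{def}
(a) We write $\partial\Omega\in W^{3/2,2}$ if $\DD\in L^2(\partial\Omega)$, that is, if $\nu\in W^{1/2,2}(\partial\Omega)$.

(b) We write $\partial\Omega\in\MM$ if multiplication by $\nu$ is bounded on $W^{1/2,2}(\partial\Omega)$. By the analogue of \eqref{eq:prod} this is equivalent to
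\begin{equation}\label{eq:trace}
\int_{\partial\Omega}w^2\DD^2\,d\sigma\lesssim\|w\|^2_{W^{1/2,2}(\partial\Omega)}\qquad\text{for all }w\in W^{1/2,2}(\partial\Omega).
\end{equation}

(c) We write $\partial\Omega\in\mathscr S(L,\delta)$ if every boundary point has a chart with $\|\nabla\varphi\|_{L^\infty}\leq L$ such that, for some $K\geq0$,
\begin{equation}\label{eq:semi}
\BB_\varphi(w)\geq-\delta[w]^2-K\|w\|_{L^2}^2\qquad\text{for all }w\in C_c^\infty(B_r';\R^{n-1}).
\end{equation}
\end{definition}

In a chart, $\nu$ and $\nabla\varphi$ are bi-Lipschitz functions of each other. So (a) and (b) say that the charts, after a cut-off, belong to $W^{3/2,2}$ and $\MM$, respectively. Taking $w=1$ shows that (b) implies (a).

\subsection{The stress field}
Let $\kappa:=\min\{p-1,(p-1)^{-1}\}$. Suppose that $P$ is a symmetric positive definite matrix and that the ratio of any two of its eigenvalues is at least $\kappa$. In an eigenbasis of $P$ one sees that $(P^{-1}MP):M\geq\kappa|M|^2$ for all matrices $M$. Furthermore,
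\begin{equation}\label{eq:alg}
P^{-1}M\text{ is symmetric}\quad\Longleftrightarrow\quad M^\top=P^{-1}MP,
\end{equation}
and in this case $M:M^\top\geq\kappa|M|^2$. Our main example is
\[
P(\xi):=I+(p-2)\frac{\xi\otimes\xi}{|\xi|^2},\qquad P(0):=I.
\]

Every solution satisfies
\begin{equation}\label{eq:L1}
\|V\|_{L^1(\Omega)}\lesssim\|f\|_{L^1(\Omega)}.
\end{equation}
We recall the standard proof. By homogeneity let $\|f\|_{L^1}=1$, and under (N) let $u$ have median zero. Testing with the truncation of $u$ at height $t$ gives $\int_{\{|u|<t\}}|\nabla u|^p\leq t$. Sobolev's inequality with some exponent $s>p$ then gives $|\{|u|\geq t\}|\lesssim t^{-s/p'}$. Hence $|\{|\nabla u|>\lambda\}|\lesssim t\lambda^{-p}+t^{-s/p'}$. For $t=\lambda^\gamma$ with $p/s<\gamma<1$ both terms decay with a power of $\lambda$ larger than $p-1$, which proves \eqref{eq:L1}.

We use the following classical regularity theory \cite{DiB,To,Li2}. Consider weak solutions of
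\[
-\Div\big((\mu+|\nabla v|^2)^{(p-2)/2}\nabla v\big)=f,\qquad0\leq\mu\leq1,
\]
with bounded $f$. They are locally bounded and of class $C^{1,\beta}$, for some $\beta>0$, in the interior and up to any $C^{1,\alpha}$-portion of the boundary on which (D) or (N) holds. The local bounds depend on the geometry, $\|v\|_{W^{1,p}}$ and $\|f\|_{L^\infty}$, but not on $\mu$. If $\mu>0$ and the data are smooth, Schauder theory shows that $v$ is smooth up to this portion.

\subsection{The problem above a graph}
The next identity is a version of \cite[Theorem 3.1.1.1]{Gr}. What matters for us is that the matrices $X_\ell$ do not depend on $\varphi$.

\begin{lemma}\label{lem:id}
Let $\varphi$ be smooth and $G=\{x_n>\varphi(x')\}$. Let $W\in C_c^\infty(\overline G;\R^n)$ be either everywhere tangential or everywhere normal on $\partial G$, and put $w(y)=W(y,\varphi(y))$. In each case there are at most $n^2$ constant matrices $X_\ell$ of operator norm at most one, depending only on $n$, such that
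\[
\int_G(\Div W)^2-\nabla W:(\nabla W)^\top\,dx=\sum_\ell\BB_\varphi(X_\ell w).
\]
\end{lemma}

\begin{proof}
The integrand is the divergence of $W\Div W-(W\cdot\nabla)W$. Let $m=(\nabla\varphi,-1)$. On $\partial G$ the chain rule gives
\[
\Div W=\Div_yw'-m\cdot\partial_nW,\qquad(W\cdot\nabla)W=(w'\cdot\nabla_y)w-(m\cdot w)\partial_nW.
\]
So the left-hand side equals $\int(m\cdot w)\Div_yw'-m\cdot(w'\cdot\nabla_y)w\,dy$. If $m\cdot w=0$, this integrand is $\nabla^2\varphi(w',w')$. If $w=tm$ for a scalar function $t$, the derivatives of $t$ cancel and the integrand is
\[
|w|^2\Delta\varphi-\nabla^2\varphi(w',w')=\sum_{i<n}\nabla^2\varphi(w_ne_i,w_ne_i)+\sum_{i<j<n}\nabla^2\varphi(w_ie_j-w_je_i,w_ie_j-w_je_i).\qedhere
\]
\end{proof}

If $\|\nabla\varphi\|_{L^\infty}\leq L$, the trace theorem and an integration in $x_n$ give
\begin{equation}\label{eq:tr}
[w]\leq C(n,L)\|\nabla W\|_{L^2(G)},\qquad\|w\|_{L^2}^2\leq2\|W\|_{L^2(G)}\|\nabla W\|_{L^2(G)}.
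\end{equation}

Now fix a solution $u$ and a chart. Let $\varphi_k$ be the mollification of $\varphi$ at scale $1/k$ with a non-negative kernel. Set $T_k(x):=x+(\varphi_k-\varphi)(x')e_n$ and $Q^k:=T_k(Q_r)$. The maps $T_k$ preserve volume and are uniformly bi-Lipschitz.

\begin{lemma}\label{lem:app}
There are functions $f_k$ and fields $V_k$ on $Q^k$, smooth up to the graph of $\varphi_k$, with the following properties.

{\rm(a)} We have $f_k\circ T_k\to f$ in $L^2(Q_r)$ and $V_k\circ T_k\to V$ in $L^1(Q_r)$. If $\varphi\in C^{1,\alpha}$, the latter convergence is uniform on $Q_{r/2}$.

{\rm(b)} Let $\eta\in C_c^\infty(Z_{r/2})$, $W_k=\eta V_k$ and $w_k(y)=W_k(y,\varphi_k(y))$. For large $k$,
\begin{equation}\label{eq:basic}
\frac\kappa2\int_{Q^k}|\nabla W_k|^2\leq C(n,p)\int_{Q^k}\big(\eta^2f_k^2+|\nabla\eta|^2|V_k|^2\big)-\sum_\ell\BB_{\varphi_k}(X_\ell w_k).
\end{equation}
\end{lemma}

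\begin{proof}
Choose smooth $f_k$ with $|f_k|\leq\|f\|_{L^\infty}$ and $f_k\circ T_k\to f$ in $L^2(Q_r)$. Let $Y$ consist of the functions in $W^{1,p}(Q_r)$ which vanish on $\partial Q_r$ under (D), and on $\partial Q_r\setminus\partial\Omega$ under (N). Then $u$ is the unique minimiser of $I(v)=\int_{Q_r}\frac1p|\nabla v|^p-fv$ in $u+Y$. Let $U_k$ minimise
\[
I_k(v)=\int_{Q_r}\tfrac1p\big(\tfrac1k+|J_k\nabla v|^2\big)^{p/2}-(f_k\circ T_k)v,\qquad J_k:=(\nabla T_k)^{-\top},
\]
in $u+Y$. Put $u_k=U_k\circ T_k^{-1}$ and $V_k=(\frac1k+|\nabla u_k|^2)^{(p-2)/2}\nabla u_k$. Then $-\Div V_k=f_k$ in $Q^k$, and (D) or (N) holds on the graph of $\varphi_k$. Hence $V_k$ is smooth up to this graph and is normal or tangential there.

The matrices $J_k^{\pm1}$ are bounded and tend to the identity a.e. Thus $I_k(U_k)\leq I_k(u)\to I(u)$, and $(U_k)$ is bounded in $W^{1,p}$. By lower semicontinuity every weak limit minimises $I$. It follows that $U_k\rightharpoonup u$, $J_k\nabla U_k\rightharpoonup\nabla u$ and $\|J_k\nabla U_k\|_{L^p}\to\|\nabla u\|_{L^p}$. By uniform convexity $J_k\nabla U_k\to\nabla u$ in $L^p$, which gives the convergence of $V_k\circ T_k$. If $\varphi\in C^{1,\alpha}$, the uniform $C^{1,\beta}$-bounds make these fields bounded and equicontinuous on $Q_{r/2}$. This proves (a).

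By the chain rule $\nabla V_k=P\nabla^2u_k$ with a matrix $P$ as in \eqref{eq:alg}. So $\nabla V_k:(\nabla V_k)^\top\geq\kappa|\nabla V_k|^2$, and Young's inequality gives
\[
\nabla W_k:(\nabla W_k)^\top\geq\tfrac\kappa2|\nabla W_k|^2-C|\nabla\eta|^2|V_k|^2.
\]
Since $\Div W_k=-\eta f_k+V_k\cdot\nabla\eta$, Lemma \ref{lem:id} yields (b).
\end{proof}

The same proof applies to a ball compactly contained in $\Omega$. In that case $T_k$ is the identity and there is no boundary term.

\section{The problem in Lipschitz domains}\label{sec:Lip}

\begin{theorem}\label{thm:Lip}
Let $n\geq2$, $1<p<\infty$ and $L>0$. There is $\delta=\delta(n,p,L)>0$ such that \eqref{eq:aim} holds, under {\rm(D)} and under {\rm(N)}, in every bounded Lipschitz domain with $\partial\Omega\in\mathscr S(L,\delta)$.
\end{theorem}

\begin{remark}
Condition \eqref{eq:semi} is satisfied in each of the following cases.
\begin{itemize}
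\item The function $\varphi$ is convex on $B_r'$. Then $\BB_\varphi\geq0$.
\item The norm $\|\varphi\|_{\MM}$ is small. This follows from the first inequality in \eqref{eq:form}.
\item Condition \eqref{eq:CM} holds with a small constant. Then Maz'ya's capacitary criterion for trace inequalities \cite{Ma} bounds even $\int|\nabla^2\varphi||w|^2$.
\end{itemize}
As $\BB_\varphi$ is linear in $\varphi$, sums of such functions are admissible too. For example, a convex polyhedral chart may be perturbed by any $C^{1,\alpha}$-function with $\alpha>1/2$. Indeed, for such a function $\psi$ with compact support, $D_{\nabla\psi}$ is bounded, and $\|\nabla\psi\|_{L^\infty}$ can be made small by subtracting an affine function and localising.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:Lip}]
Fix a chart satisfying \eqref{eq:semi}. By Fubini's theorem, $\BB_{\varphi_k}(w)$ is an average of the values of $\BB_\varphi$ at translates of $w$ by vectors of length at most $1/k$. Hence \eqref{eq:semi} holds for $\varphi_k$, with the same constants, if $w$ is supported in $B'_{r/2}$ and $k$ is large. By \eqref{eq:tr},
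\[
-\sum_\ell\BB_{\varphi_k}(X_\ell w_k)\leq C(n,L)\,\delta\,\|\nabla W_k\|_{L^2}^2+2n^2K\|W_k\|_{L^2}\|\nabla W_k\|_{L^2}.
\]
Choose $\delta$ with $C(n,L)\delta\leq\kappa/4$. Then \eqref{eq:basic} gives
\begin{equation}\label{eq:loc}
\|\nabla W_k\|_{L^2}\lesssim\|f_k\|_{L^2}+\big\|(|\eta|+|\nabla\eta|)V_k\big\|_{L^2},
\end{equation}
where all norms are taken over $Q^k$.

Fix $s>2$ such that $\|W_k\|_{L^s}\lesssim\|\nabla W_k\|_{L^2}$, and define $\vartheta\in(0,1)$ by $\frac12=\frac\vartheta s+1-\vartheta$. Take $\eta=\zeta^N$, where $\zeta\in C_c^\infty(Z_{r/2};[0,1])$ equals one near the origin and the integer $N$ satisfies $N(1-\vartheta)\geq1$. Then
\[
(\eta+|\nabla\eta|)|V_k|\lesssim\zeta^{N-1}|V_k|\leq|W_k|^\vartheta|V_k|^{1-\vartheta}.
\]
So the last term in \eqref{eq:loc} is at most $C\|\nabla W_k\|_{L^2}^\vartheta\|V_k\|_{L^1}^{1-\vartheta}$. By Young's inequality,
\[
\|W_k\|_{W^{1,2}}\lesssim\|f_k\|_{L^2}+\|V_k\|_{L^1}.
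\]
We let $k\to\infty$ using Lemma \ref{lem:app}(a). Together with \eqref{eq:L1} this gives $\|\eta V\|_{W^{1,2}(\Omega)}\lesssim\|f\|_{L^2(\Omega)}$.

Without the boundary term, the same argument shows that in every bounded Lipschitz domain
\begin{equation}\label{eq:int}
\|V\|_{W^{1,2}(\Omega')}\leq C(\Omega')\|f\|_{L^2(\Omega)}\qquad\text{for }\Omega'\Subset\Omega.
\end{equation}
A finite covering of $\overline\Omega$ completes the proof.
\end{proof}

\section{The problem in $C^{1,\alpha}$-domains}\label{sec:char}

In this section and in the appendices $\Omega$ is a bounded $C^{1,\alpha}$-domain with $0<\alpha<1$. In particular, $V$ is continuous on $\overline\Omega$ for every solution.

\begin{theorem}\label{thm:char}
Let $n\geq2$ and $1<p<\infty$.

{\rm(a)} If $\partial\Omega\in W^{3/2,2}$, then $V\in W^{1,2}(\Omega)$ for every $f\in L^\infty(\Omega)$, under {\rm(D)} and under {\rm(N)}. Conversely, if $V\in W^{1,2}(\Omega)$ for the solution with $f=1$ under {\rm(D)}, then $\partial\Omega\in W^{3/2,2}$.

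{\rm(b)} If $\partial\Omega\in\MM$, then \eqref{eq:aim} holds under {\rm(D)} and under {\rm(N)}. Conversely, if \eqref{eq:aim} holds under {\rm(D)}, then $\partial\Omega\in\MM$.
\end{theorem}

\begin{remark}
Neither condition involves $p$. So in a $C^{1,\alpha}$-domain the estimate \eqref{eq:aim} for the Dirichlet problem holds either for all $p\in(1,\infty)$ or for none.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:char}]
\emph{Step 1: Sufficiency in (a).} Let $\partial\Omega\in W^{3/2,2}$. We show that $V\in W^{1,2}(\Omega)$ and
\begin{equation}\label{eq:weight}
\|V\|_{W^{1,2}(\Omega)}^2\lesssim\|f\|_{L^2(\Omega)}^2+\int_{\partial\Omega}|V|^2\DD^2\,d\sigma .
\end{equation}
At a boundary point choose coordinates with $\nabla\varphi(0)=0$. Multiply $\varphi$ by a cut-off function at scale $r$ which equals one on $B_r'$. For small $r$ we obtain a chart with
\[
\varphi\in C_c^{1,\alpha}\cap W^{3/2,2}(\R^{n-1}),\qquad\|\nabla\varphi\|_{L^\infty}\lesssim r^\alpha,
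\]
and $D_{\nabla\varphi}(y)\lesssim\DD(y,\varphi(y))+r^{-1/2}$ for $|y|<r/2$. By \eqref{eq:form} and \eqref{eq:tr},
\[
\sum_\ell|\BB_{\varphi_k}(X_\ell w_k)|\lesssim r^\alpha\|\nabla W_k\|_{L^2}^2+\|\nabla W_k\|_{L^2}\|w_kD_{\nabla\varphi_k}\|_{L^2}.
\]
We fix $r$ so small that the first term is absorbed in \eqref{eq:basic}. This gives
\[
\|\nabla W_k\|_{L^2}^2\lesssim\|f_k\|_{L^2}^2+\big\||\nabla\eta|V_k\big\|_{L^2}^2+\|w_kD_{\nabla\varphi_k}\|_{L^2}^2 .
\]
Now $V_k\circ T_k\to V$ uniformly on $Q_{r/2}$, and
\[
\|D_{\nabla\varphi_k}-D_{\nabla\varphi}\|_{L^2}\leq[\nabla\varphi_k-\nabla\varphi]\to0.
\]
Hence we may pass to the limit. A finite covering and \eqref{eq:int} show that $V\in W^{1,2}(\Omega)$. They also give \eqref{eq:weight} with the additional terms $\|V\|_{L^2(\Omega)}^2+\|V\|^2_{L^2(\partial\Omega)}$ on the right. By compactness of the two embeddings, these are at most $\tau\|V\|_{W^{1,2}}^2+C_\tau\|V\|_{L^1}^2$ for every $\tau>0$. So \eqref{eq:L1} removes them.

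\smallskip
\emph{Step 2: Sufficiency in (b).} Let $\partial\Omega\in\MM$. By Step 1 we know that $V\in W^{1,2}(\Omega)$. Fix $\varepsilon>0$, and let $q<2$, $\theta$ and $C_\varepsilon$ be as in Lemma \ref{lem:decay}. We use the quantities $E,G,F,m$ defined before that lemma. Choose $r_0\leq1/C_\varepsilon$ with $C_\varepsilon r_0^\alpha\leq\varepsilon$ and put $r_j=2^{-j}r_0$. In this step the constants hidden in $\lesssim$ do not depend on $\varepsilon$.

Let $x\in\partial\Omega$. The means of $V$ over $Q_{\theta r_j}(x)$ converge to $V(x)$, and consecutive means differ by at most $2^nE(\theta r_j)$. By Lemma \ref{lem:decay},
\begin{equation}\label{eq:sum}
|V(x)|\lesssim m(\theta r_0)+\sum_{j\geq0}\big(\varepsilon G(r_j)+C_\varepsilon F(r_j)+C_\varepsilon r_j^\alpha m(r_j)\big).
\end{equation}
Denote the Hardy--Littlewood maximal function of $g$ by $g^*$, and set
\[
h:=\varepsilon\big((|\nabla V|^q\mathbf 1_\Omega)^*\big)^{1/q}+C_\varepsilon|f|\mathbf 1_\Omega .
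\]
Since $q<2$, the maximal theorem gives
\[
\|h\|_{L^2(\R^n)}\lesssim\varepsilon\|\nabla V\|_{L^2(\Omega)}+C_\varepsilon\|f\|_{L^2(\Omega)}.
\]
As $Q_r(x)\subset B_{2r}(x)$, we have $\varepsilon G(r)+C_\varepsilon F(r)\lesssim r\fint_{B_{2r}(x)}h$. The sum of these terms over $r=r_j$ is bounded by a multiple of
\[
\int_{B_{2r_0}(x)}\frac{h(z)}{|x-z|^{n-1}}\,dz\lesssim(\mathcal G*h)(x).
\]
Here $\mathcal G$ is the Bessel kernel of order one, so that $\|\mathcal G*h\|_{W^{1,2}(\R^n)}\lesssim\|h\|_{L^2(\R^n)}$.

Next, let $\overline V\in W^{1,2}(\R^n)$ be a Sobolev extension of $V$ and put $\mathcal K(z)=C_\varepsilon|z|^{\alpha-n}\mathbf 1_{\{|z|<2r_0\}}$. Then
\[
\sum_jC_\varepsilon r_j^\alpha m(r_j)\lesssim(\mathcal K*|\overline V|)(x),\qquad\big\|\mathcal K*|\overline V|\big\|_{W^{1,2}(\R^n)}\lesssim\varepsilon\|V\|_{W^{1,2}(\Omega)},
\]
because $\|\mathcal K\|_{L^1}\lesssim C_\varepsilon r_0^\alpha\leq\varepsilon$. Finally, $m(\theta r_0)\leq C_\varepsilon'\|f\|_{L^2}$ by \eqref{eq:L1}. Thus \eqref{eq:sum} becomes
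\[
|V|\lesssim\mathcal G*h+\mathcal K*|\overline V|+C'_\varepsilon\|f\|_{L^2}\qquad\text{everywhere on }\partial\Omega .
\]

Inequality \eqref{eq:trace} and the trace theorem apply to the pointwise values of the two convolutions. To see this, replace $h$ and $\mathcal K$ by their truncations, which makes the convolutions continuous, and use monotone convergence. We obtain
\[
\int_{\partial\Omega}|V|^2\DD^2\,d\sigma\lesssim\varepsilon^2\|V\|_{W^{1,2}(\Omega)}^2+C''_\varepsilon\|f\|_{L^2(\Omega)}^2 .
\]
Inserting this into \eqref{eq:weight} and choosing $\varepsilon$ small proves \eqref{eq:aim}.

\smallskip
\emph{Step 3: Necessity.} Let $w_0\in C^\infty(\R^n)$ be positive. Let $f\geq0$ be given by Lemma \ref{lem:barrier}, and suppose that the corresponding stress under (D) lies in $W^{1,2}(\Omega)$. Since $u\geq0$, inequality \eqref{eq:sharp} applies. With $|V|\gtrsim w_0$ on $\partial\Omega$ and the trace theorem it gives
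\begin{equation}\label{eq:nec}
\int_{\partial\Omega}w_0^2\DD^2\,d\sigma\lesssim\int_{\partial\Omega}\int_{\partial\Omega}\frac{|V(x)-V(z)|^2}{|x-z|^n}\,d\sigma\,d\sigma\lesssim\|V\|_{W^{1,2}(\Omega)}^2 .
\end{equation}
For $w_0=1$ the function $f$ is a positive constant. By homogeneity, \eqref{eq:nec} then proves the converse in (a).

If \eqref{eq:aim} holds, the right-hand side of \eqref{eq:nec} is bounded by a multiple of $\|w_0\|^2_{W^{1/2,2}(\partial\Omega)}$. For an arbitrary smooth $w$ we take $w_0=(w^2+t)^{1/2}$ and let $t\to0$. This gives \eqref{eq:trace} for smooth $w$. Density and Fatou's lemma give it in general.
\end{proof}

\begin{corollary}
Let $n\geq2$ and $1<p<\infty$. If $\alpha>1/2$, then \eqref{eq:aim} holds under {\rm(D)} and {\rm(N)} in every bounded $C^{1,\alpha}$-domain. There is a bounded $C^{1,1/2}$-domain, the same for all $p$, in which the solution with $f=1$ under {\rm(D)} has $V\notin W^{1,2}(\Omega)$.
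\end{corollary}

\begin{proof}
For $\alpha>1/2$ the function $\DD$ is bounded, so \eqref{eq:trace} holds. For the second claim let $\partial\Omega$ contain the graph of $\varphi(y)=\sum_{j\geq0}2^{-3j/2}\cos(2^jy_1)$ over a large ball. The lacunary series $\partial_1\varphi$ belongs to $C^{1/2}$. Its $W^{1/2,2}$-seminorm over a period is infinite, because $\sum_j2^j(2^{-j/2})^2=\infty$.
\end{proof}

\appendix

\section{Decay at the boundary}\label{sec:A}

We first study the fields which arise as blow-up limits. They have less than square integrable gradients, since Step 2 above needs an exponent $q<2$.

\begin{lemma}\label{lem:limit}
There are $q\in(1,2)$, $\beta\in(0,1)$ and $C$, depending only on $n$ and $p$, with the following property. Let $W\in W^{1,q}(B_1;\R^n)$ satisfy
\[
\Div W=0,\qquad(\nabla W)^\top=P^{-1}\nabla W\,P\quad\text{a.e.}
\]
Assume one of the following:
\begin{itemize}
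\item[(i)] $P=P(e)$ for a constant unit vector $e$;
\item[(ii)] $P=P(W)$ and, if $p>2$, the field $|W|^{p'-2}W$ is a gradient.
\end{itemize}
Then $\osc_{B_\theta}W\leq C\theta^\beta\|\nabla W\|_{L^q(B_1)}$ for $0<\theta\leq1/4$.
\end{lemma}

\begin{proof}
We may assume that $\|\nabla W\|_{L^q(B_1)}=1$. The row-wise divergence of $(\nabla W)^\top$ is $\nabla\Div W=0$. Hence
\begin{equation}\label{eq:lin}
\Div(\mathcal A\nabla W)=0,\qquad\mathcal A(x)M:=P(x)^{-1}MP(x).
\end{equation}
This is a linear system with bounded symmetric coefficients and $\mathcal AM:M\geq\kappa|M|^2$. By the perturbation argument of Meyers \cite{Me}, which applies unchanged to such systems, there is $q=q(n,p)<2$ such that $\Div\mathcal A\nabla:W^{1,q}_0(B_1)\to W^{-1,q}(B_1)$ is an isomorphism. We take $q>2n/(n+2)$.

For $\zeta\in C_c^\infty(B_1)$, Sobolev's embedding shows that
\[
\Div\mathcal A\nabla(\zeta W)=\Div\mathcal A(W\otimes\nabla\zeta)+(\mathcal A\nabla W)\nabla\zeta\in W^{-1,2}(B_1).
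\]
By the Lax--Milgram lemma and uniqueness in $W_0^{1,q}$ we get $W\in W^{1,2}_{\rm loc}(B_1)$. Also $\|W-c\|_{L^2(B_1)}\lesssim1$, where $c=\langle W\rangle_{B_1}$. In case (i) the coefficients are constant and the claim follows.

Consider case (ii). The matrix $S=P^{-1}\nabla W$ is symmetric by \eqref{eq:alg}. Where $W\neq0$, put $e=W/|W|$. Then $\nabla|W|=(p-1)Se$, and so
\[
\mathcal A\nabla W:(W\otimes\nabla|W|)=(\nabla W\,W)\cdot\nabla|W|=(p-1)|W|\,PSe\cdot Se\geq0 .
\]
We test \eqref{eq:lin} with $\zeta^2HW$, where $H=\min\{|W|,t\}^{2\gamma}$ and $\gamma,t>0$. The term containing $\nabla H$ is non-negative, whence
\[
\int\zeta^2H|\nabla W|^2\lesssim\int|\nabla\zeta|^2H|W|^2 .
\]
Moser's iteration gives $\sup_{B_{3/4}}|W|\lesssim\|W\|_{L^2(B_1)}\lesssim1+|c|$.

The field $|W|^{p'-2}W$ is a gradient in $B_{3/4}$. For $p>2$ this is assumed. For $p\leq2$ it is a $C^1$-function of the bounded field $W$, and its derivative $|W|^{p'-2}S$ is symmetric. Thus $W$ is the stress of a Lipschitz $p$-harmonic function. By interior $C^{1,\beta}$-regularity and homogeneity,
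\[
\|W\|_{C^\beta(\overline B_{1/2})}\lesssim1+|c|
\]
for some $\beta=\beta(n,p)$. This proves the claim if $|c|\leq c_0$, for any fixed $c_0$.

If $|c|>c_0$ and $c_0=c_0(n,p)$ is large, the last estimate and $\|W-c\|_{L^2}\lesssim1$ force $|W-c|\leq|c|/2$ in $B_{1/2}$. Then the $C^\beta$-norm of $P(W)$ in $B_{1/2}$ is bounded independently of $c$. Schauder's estimate for \eqref{eq:lin}, applied to $W-c$, gives $\sup_{B_{1/4}}|\nabla W|\lesssim1$.
\end{proof}

For $x\in\partial\Omega$ we use the chart at $x$ with $\nabla\varphi(0)=0$ and denote its sets $Q_r$ by $Q_r(x)$. For small $r$, uniformly in $x$, we have $|\nabla\varphi|\lesssim r^\alpha$ on $B_r'$ and $Q_r(x)\subset B_{2r}(x)$. With $q$ from Lemma \ref{lem:limit} set
\begin{align*}
E(r)&=\fint_{Q_r(x)}\big|V-\langle V\rangle_{Q_r(x)}\big|,&
G(r)&=r\Big(\fint_{Q_r(x)}|\nabla V|^q\Big)^{1/q},\\
F(r)&=r\fint_{Q_r(x)}|f|,&
m(r)&=\fint_{Q_r(x)}|V|.
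\end{align*}

\begin{lemma}\label{lem:decay}
For every $\varepsilon>0$ there are $\theta\in(0,1/8]$ and $C_\varepsilon\geq1$ with the following property. For every solution under {\rm(D)} or {\rm(N)} with $V\in W^{1,2}(\Omega)$, every $x\in\partial\Omega$ and every $r\leq1/C_\varepsilon$,
\[
E(\theta r)\leq\varepsilon G(r)+C_\varepsilon\big(F(r)+r^\alpha m(r)\big).
\]
\end{lemma}

\begin{proof}
On the open set $\{V\neq0\}$ the matrix $|V|^{p'-2}P(V)^{-1}\nabla V=\nabla^2u$ is symmetric, and $\nabla V=0$ a.e.\ on $\{V=0\}$. By \eqref{eq:alg},
\begin{equation}\label{eq:struct}
(\nabla V)^\top=P(V)^{-1}\nabla V\,P(V)\qquad\text{a.e.\ in }\Omega.
\end{equation}

The number $\theta$ will be fixed at the end in terms of $n$, $p$ and $\varepsilon$. Suppose that the claim fails with $C_\varepsilon=k$ for solutions $u_k$, all under the same boundary condition, points $x_k$ and radii $r_k\leq1/k$. Denote the corresponding quantities by $E_k$, $G_k$, $F_k$ and $m_k$, the last three being evaluated at $r_k$. By Poincar\'e's inequality $E_k(\theta r_k)\lesssim\theta^{-n}G_k$. Hence $G_k>0$ and
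\begin{equation}\label{eq:small}
(F_k+r_k^\alpha m_k)/G_k\to0 .
\end{equation}

\emph{Blow-up.} Let $Q=B_1'\times(0,1)$ and $\Gamma=B_1'\times\{0\}$. In the chart at $x_k$, with graph function $\varphi^k$, put
\[
\Phi_k(y)=\big(r_ky',\,r_ky_n+\varphi^k(r_ky')\big).
\]
With $V_k$ now denoting the stress of $u_k$, define on $Q$
\[
\widetilde V_k=G_k^{-1}V_k\circ\Phi_k,\qquad M_k=r_kG_k^{-1}(\nabla V_k)\circ\Phi_k .
\]
Then $\fint_Q|M_k|^q=1$ and $\nabla\widetilde V_k=M_k(I+O(r_k^\alpha))$. By \eqref{eq:small}, $\operatorname{tr}M_k\to0$ in $L^1(Q)$ and $r_k^\alpha\|\widetilde V_k\|_{L^1(Q)}\to0$.

Let $\Pi\xi=(\xi',0)$ under (D) and $\Pi\xi=\xi_ne_n$ under (N). The boundary condition gives $|\Pi\widetilde V_k|\lesssim r_k^\alpha|\widetilde V_k|$ on $\Gamma$. By the trace theorem, $\Pi\widetilde V_k\to0$ in $L^1(\Gamma)$. In particular, $\Pi\langle\widetilde V_k\rangle_Q$ is bounded. So with $c_k=(I-\Pi)\langle\widetilde V_k\rangle_Q$ the sequence $\widetilde V_k-c_k$ is bounded in $W^{1,q}(Q)$. Along a subsequence it converges weakly in $W^{1,q}(Q)$, strongly in $L^q(Q)$ and a.e. Its limit $W$ satisfies
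\[
M_k\rightharpoonup\nabla W,\qquad\Div W=0,\qquad\Pi W=0\text{ on }\Gamma,\qquad\fint_Q|\nabla W|^q\leq1 .
\]
After passing to a further subsequence, one of two cases occurs.

(i) We have $|c_k|\to\infty$ and $c_k/|c_k|\to e$, where $\Pi e=0$. Then $P(\widetilde V_k)\to P(e)$ a.e., and \eqref{eq:struct} passes to the limit with $P=P(e)$.

(ii) The sequence $c_k$ converges. We add its limit to $W$, so that $\widetilde V_k\to W$. Then $P(\widetilde V_k)\to P(W)$ a.e.\ on $\{W\neq0\}$, while $\nabla W=0$ a.e.\ on $\{W=0\}$. So $W$ satisfies \eqref{eq:struct}. If $p>2$, the map $\xi\mapsto|\xi|^{p'-2}\xi$ is H\"older continuous. Hence the gradients of $r_k^{-1}G_k^{-1/(p-1)}u_k\circ\Phi_k$ converge in $L^1(Q)$ to $|W|^{p'-2}W$. This field is therefore the gradient of a function $v$, and under (D) we may take $v=0$ on $\Gamma$.

\emph{Reflection.} Let $R=\operatorname{diag}(1,\dots,1,-1)$. We extend $W$ across $\Gamma$ by
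\[
W(Ry)=-RW(y)\quad\text{under (D)},\qquad W(Ry)=RW(y)\quad\text{under (N)}.
\]
The components extended oddly are those of $\Pi W$, so the extension belongs to $W^{1,q}(B_1)$ and is divergence free. We have $P(\pm R\xi)=RP(\xi)R$, and $RP(e)R=P(e)$ in case (i). Hence the identity for $(\nabla W)^\top$ is preserved. In case (ii) with $p>2$ we extend $v$ oddly under (D) and evenly under (N). Thus Lemma \ref{lem:limit} applies and gives
\[
\varepsilon\leq\lim_{k\to\infty}\frac{E_k(\theta r_k)}{G_k}=\fint_{\theta Q}\big|W-\langle W\rangle_{\theta Q}\big|\leq\osc_{B_{2\theta}}W\leq C(n,p)\,\theta^\beta .
\]
This is a contradiction if $\theta$ was chosen with $C(n,p)\theta^\beta<\varepsilon$.
\end{proof}

\section{Solutions with large stress at the boundary}\label{sec:B}

\begin{lemma}\label{lem:barrier}
For every positive $w_0\in C^\infty(\R^n)$ there is a non-negative $f\in L^\infty(\Omega)$ with
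\[
\|f\|_{L^2(\Omega)}\lesssim\|w_0\|_{W^{1/2,2}(\partial\Omega)}
\]
such that the solution under {\rm(D)} satisfies $|V|\gtrsim w_0$ on $\partial\Omega$. The constants do not depend on $w_0$. If $w_0=1$, then $f$ is a positive constant.
\end{lemma}

\begin{proof}
Let $d$ be the distance to $\partial\Omega$. There is a regularised distance $\varrho\in C^{1,\alpha}(\overline\Omega)\cap C^2(\Omega)$ which is comparable to $d$, satisfies $|\nabla^2\varrho|\lesssim d^{\alpha-1}$, and has $|\nabla\varrho|\gtrsim1$ near $\partial\Omega$, see \cite{Li1}. Put $U=\varrho+\varrho^{1+\alpha/2}$. Its Hessian is a positive multiple of $\varrho^{\alpha/2-1}\nabla\varrho\otimes\nabla\varrho$ plus $O(\varrho^{\alpha-1})$. So there is $d_0>0$ such that
\begin{equation}\label{eq:U}
1\lesssim|\nabla U|\lesssim1,\qquad P(\xi):\nabla^2U\geq0\quad\text{for all }\xi\in\R^n,\qquad\text{where }0<d<d_0 .
\end{equation}

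Let $w\in C^1(\overline\Omega)$ be the harmonic function with boundary values $w_0$. It is positive, and $\|w\|_{W^{1,2}(\Omega)}\lesssim\|w_0\|_{W^{1/2,2}(\partial\Omega)}$. For a large constant $\Lambda$ define
\[
f(x):=\Lambda\sup_{B(x,d(x)/2)}\big(w+|\nabla w|+d(x)|\nabla^2w|\big).
\]
Interior estimates for harmonic functions give
\[
f(x)^2\lesssim\Lambda^2\fint_{B(x,3d(x)/4)}\big(w^2+|\nabla w|^2\big).
\]
So $f$ is bounded, and $\|f\|_{L^2}\lesssim\Lambda\|w\|_{W^{1,2}}$ by Fubini's theorem. Let $u\geq0$ be the corresponding solution. We claim that
\[
u\geq\underline u:=aU,\qquad a:=w^{1/(p-1)}.
\]

Consider the open set
\[
\mathcal O:=\{x\in\Omega:\ d<d_0\ \text{ and }\ d|\nabla w|<\tau w\}.
\]
Here $\tau\in(0,1)$ is so small that $U|\nabla a|\leq\frac12a|\nabla U|$ in $\mathcal O$. It does not depend on $w$. In $\mathcal O$ the quantity $|\nabla\underline u|$ is comparable to $a$. By \eqref{eq:U},
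\begin{align*}
-\Div\big(|\nabla\underline u|^{p-2}\nabla\underline u\big)&=-|\nabla\underline u|^{p-2}P(\nabla\underline u):\nabla^2\underline u\\
&\leq Ca^{p-2}\big(|\nabla a|+d|\nabla^2a|\big)\leq C\big(|\nabla w|+d|\nabla^2w|\big).
\end{align*}
This is at most $f$ if $\Lambda$ is large.

Now let $x\in\Omega\setminus\mathcal O$. Then $w(x)+|\nabla w(x)|\gtrsim w(x)/d(x)$. For $z\in B(x,d(x)/4)$ we have $x\in B(z,d(z)/2)$, and so $f(z)\gtrsim\Lambda w(x)/d(x)$. We compare $u$ with the radial solution in $B(x,d(x)/4)$ which has constant right-hand side and zero boundary values. This gives
\[
u(x)\gtrsim\Big(\frac{\Lambda w(x)}{d(x)}\Big)^{1/(p-1)}d(x)^{p'}=\Lambda^{1/(p-1)}a(x)d(x).
\]
Hence $u(x)\geq\underline u(x)$ if $\Lambda$ is large, independently of $w$.

Both functions are continuous on $\overline\Omega$ and vanish on $\partial\Omega$. So for $t>0$ the function $(\underline u-u-t)_+$ has compact support in $\mathcal O$. Testing with it and using the strict monotonicity of $\xi\mapsto|\xi|^{p-2}\xi$ shows that it vanishes. This proves the claim. Since $u\in C^1(\overline\Omega)$, we conclude that $\partial_\nu u\geq a\,\partial_\nu U\gtrsim a$ on $\partial\Omega$, that is, $|V|\gtrsim w_0$.
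\end{proof}

\end{document}
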